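\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{times}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{cor*}{Corollary}

\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\sfA}{\mathsf{A}}
\newcommand{\sfE}{\mathsf{E}}
\newcommand{\sfP}{\mathsf{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\hat}[1]{\widehat{#1}}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{\Large POINTWISE CONVERGENCE OF NON-CONVENTIONAL ERGODIC AVERAGES FOR COMMUTING ACTIONS OF AMENABLE GROUPS}
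\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $T_1,\ldots,T_d$ be commuting probability-preserving actions of a countable amenable group $G$. By theorems of Zorin-Kranich and Austin, the averages of $\prod_i f_i\circ T_1^g\cdots T_i^g$ along a F\o lner sequence converge in norm. We prove that, for every $d$, they converge almost everywhere along word balls if $G$ has polynomial growth, and along any exhausting chain of finite subgroups if $G$ is locally finite. In the second case their fluctuations obey a bound which does not depend on the group. For an arbitrary amenable group we prove almost everywhere convergence in density along a subsequence of any two-sided F\o lner sequence, the subsequence being the same for all actions. The proof rests on an entropy argument which replaces the number of scales by its logarithm and can be iterated.
\end{abstract}

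\tableofcontents

\section{Introduction}

Suppose that $T_1,\ldots,T_d$ are measure-preserving actions of a countable amenable group $G$ on a probability space $(\Omega,\mu)$, and that $T_i^gT_j^h=T_j^hT_i^g$ whenever $i\neq j$. For $f_1,\ldots,f_d\in L^\infty(\mu)$ and a finite set $F\subseteq G$, put
\[\Lambda_F:=\frac1{|F|}\sum_{g\in F}\prod_{i=1}^d(f_i\circ T_1^g\cdots T_i^g).\]
Bergelson, McCutcheon and Zhang~\cite{BMZ} introduced these averages and treated the case $d=2$. For general $d$, Zorin-Kranich~\cite{ZK}, following Walsh~\cite{Wal}, and Austin~\cite[Theorem A]{Aus} showed that they converge in $L^2(\mu)$ along any left F\o lner sequence. We write $\Lambda$ for the limit. Our purpose is to obtain convergence at almost every point.

A sequence $(s_n)$ has \textbf{$K$ fluctuations of size $\eps$} if there are $n_1<n_1'\leq n_2<\cdots\leq n_K<n_K'$ with $|s_{n_j}-s_{n'_j}|\geq\eps$ for all $j$.

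\begin{thmA}
Suppose that either
\begin{itemize}
\item[i)] $G$ has polynomial growth, and $F_n$ is the ball of radius $n$ for a finite symmetric generating set; or
\item[ii)] $F_1\leq F_2\leq\cdots$ are finite subgroups with union $G$.
\end{itemize}
Then $\Lambda_{F_n}\to\Lambda$ almost everywhere, for every $d$ and all $f_1,\ldots,f_d\in L^\infty(\mu)$.

In case (ii) there is a number $K$, depending only on $d$ and $\eps$, such that if $|f_i|\leq1$ for all $i$, then the set where $(\Lambda_{F_n})_n$ has $K$ fluctuations of size $\eps$ has measure at most $\eps$.
\end{thmA}

\begin{thmB}
Every two-sided F\o lner sequence in a countable amenable group has a subsequence $(\Phi_k)_k$ such that, for every $d$, all commuting actions $T_1,\ldots,T_d$ and all $f_1,\ldots,f_d\in L^\infty(\mu)$,
\[\frac1n\sum_{k=1}^n|\Lambda_{\Phi_k}-\Lambda|\longrightarrow0\quad\hbox{almost everywhere.}\]
\end{thmB}

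In particular, each countable amenable group carries one asymptotically invariant sequence of finitely supported probability measures along which all of these averages converge pointwise. Theorem A also gives a pointwise form of multiple recurrence.

\begin{cor*}
In the setting of Theorem A, let $A\subseteq\Omega$ be measurable. For almost every $\omega\in A$, the density along $(F_n)_n$ of
$\{g\,|\ T_1^g\cdots T_i^g\omega\in A\ \forall i\leq d\}$
exists and is positive.
\end{cor*}

Indeed, if $A'\subseteq A$ is the set where this density vanishes, then~\cite[Theorem B]{Aus}, applied to $A'$ and the actions $\mathrm{id},T_1,\ldots,T_d$, forces $\mu(A')=0$.

For $d=1$, pointwise convergence holds along tempered F\o lner sequences, by Lindenstrauss' theorem~\cite{Lin}. The earlier work known to us for $d\geq2$ concerns $G=\bbZ$, where $\Lambda_F$ is the multiple ergodic average of $d$ arbitrary commuting transformations. Bourgain~\cite{Bou} handled two powers of one transformation. Huang, Shao and Ye~\cite{HSY} and Donoso and Sun~\cite{DS} handled distal systems. The recent preprint~\cite{OAI} treats any number of powers of a mixing transformation, using a companion result for three powers of a general one. Quantitative forms of norm convergence are obtained in~\cite{DDRST}. We use none of these results, and our argument makes no use of commutativity in $G$.

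We start from a change of variables familiar from the hypergraph approach to corners~\cite{Sol} and from Tao's proof of norm convergence~\cite{Tao08}. After it, the $j^{\rm th}$ function does not depend on the $j^{\rm th}$ of $d$ independent coordinates. We reveal these coordinates gradually, from large scales to small. The main technical result, Theorem~\ref{thm:main}, says that a large average at an arbitrarily chosen scale is accounted for by a bounded list of simpler functions.

It is easy to find such a list whose length $\lambda$ depends on the number of scales. Each function then needs only a few entries of that list, so its choices take $O(\log\lambda)$ bits. Section~\ref{sec:pred} shows that such choices can be imitated using a number of samples which is polynomial in the number of bits. This replaces $\lambda$ by a power of $\log\lambda$, and iteration removes $\lambda$ altogether.

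Several ingredients are borrowed. Energy increments are used as in~\cite{Tao08,Wal}. Gaining approximate independence by conditioning on a few frozen copies comes from the information-theoretic regularity lemma~\cite{Tao06} and the `pinning' argument of~\cite{Mon,RT}. Our resampling of variables one face at a time is modelled on the representation of exchangeable arrays~\cite{Ald}.

We have not been able to remove the average over $k$ from Theorem B. Does every countable amenable group have a F\o lner sequence for which the conclusion of Theorem A holds?

\section{Generalities on protocols and averaging schemes}

\subsection{Preliminaries}

Fix $d$. A \textbf{face} is a proper subset of $[d]:=\{1,\ldots,d\}$, and $\hat B:=[d]\setminus B$. Implied constants may depend on $d$ and on the constant $c$ in Definition~\ref{dfn:scheme}. An assertion holds \textbf{with failure $\eta$} if it is false with probability at most $\eta$.

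Let $x=(x_1,\ldots,x_d)$ be a tuple of independent finite-valued random variables. A \textbf{protocol} is a filtration $(\cF_t)_{t\geq0}$ of $\sigma(x)$, with $\cF_0$ trivial, such that at each step each atom is either kept or split in two according to the value of one coordinate. We require both parts to have conditional probability at least $1/3$. The coordinates remain independent on every atom.

For a face $e$, let $\cF^e_t:=\cF_t\vee\sigma(x_e)$. An \textbf{$e$-stopping time} is a stopping time for this filtration, possibly infinite. An object is \textbf{known to $e$} at such a time $\tau$ if it is $\cF^e_\tau$-measurable. An \textbf{$e$-variable} is a random variable together with an $e$-stopping time, its \textbf{arrival}, at which it is known to $e$. It takes a default value if it never arrives.

An \textbf{$e$-list} is an $(\cF^e_t)$-adapted increasing family of finite sets $\cL_t$ of functions $G\to[-1,1]$. It has \textbf{size $m$} if these sets never have more than $m$ elements. Numbering the entries in order of arrival turns it into $m$ $e$-variables. If the expected number of entries is $K$, then keeping only the first $K/\eta$ of them changes the list with probability at most $\eta$. We call this \textbf{truncation}.

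A \textbf{random time} is a finite-valued function of $x$ and of some independent auxiliary randomness. It need not be a stopping time.

Now suppose that we are given a protocol, an integer $\Delta\geq1$, a random time $\ell\in\Delta\bbN$ and a $G$-valued function $u$ of $x$. Suppose also that for each $x$ and $t\in\Delta\bbN$ we are given a number $N_t$ and a probability measure on $G$, whose integral is written $\av{\cdot}_t$. Put $N:=N_\ell$ and $\av\cdot:=\av\cdot_\ell$. For a function $h$ on $G$, let
\[\sfE^e_th:=\sfE(h(u)\,|\,\cF^e_t).\]
If $h$ is an $e$-variable, this is a martingale from its arrival onwards.

\begin{dfn}[Witnesses]
Let $[d]=B_1\sqcup\cdots\sqcup B_r$ with non-empty blocks, and let $\cL^j$ be a $\hat{B_j}$-list for each $j$. Let $\cM^j$ be a $(\hat{B_j}\cap\hat{B_r})$-list for each $j<r$. At a given outcome, the $\cM^j$ are \textbf{$\eps$-witnesses} if for all $h_j\in\cL^j_\ell$ there are $\psi_j\in\cM^j_\ell$ with
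\[|\av{\psi_1\cdots\psi_{r-1}h_r}|\geq|\av{h_1\cdots h_r}|-\eps.\]
\end{dfn}

\begin{dfn}[Averaging schemes]\label{dfn:scheme}
The data above form an \textbf{averaging scheme} with constant $c\geq1$ if the following hold for all $m\geq2$.
\begin{itemize}
\item[(H1)] For each face $e$ and $t\in\Delta\bbN$, each atom of $\cF^e_t$ carries at most $m^c$ distinguished probability measures $Q$, of density at most $c$ relative to the conditional measure. Call the functionals $h\mapsto\int\sfE^e_{t+m\Delta}h\,dQ$ its \textbf{$m$-means}. For any $e$-list $\cL$ of size $R\geq m$, with failure $1/R$: if $N\geq R^c$, then some $m$-mean of the atom at time $\ell$ is within $1/m$ of $\av\cdot$ on all of $\cL_\ell$.
\item[(H2)] For any $\lambda\geq m$, any partition and any lists $\cL^j$ of size $m$, there are lists of size $\lambda^c$ which, with failure $1/m$, are $(1/m)$-witnesses when $m^c\leq N\leq2^\lambda$.
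\end{itemize}
\end{dfn}

The next lemma uses only the definition of $m$-means. A maximum over the empty set is taken to be $0$.

\begin{lem}\label{lem:leader}
Let $\cH^1,\ldots,\cH^P$ be $e$-lists. At each $t\in\Delta\bbN$, and for each $m$-mean $\sfA$ in turn, give $\cH^j$ the score $\max_{h\in\cH^j_t}|\sfA h|$. Select the first list of highest score if that score exceeds the best score of the lists already selected by more than $1/m$. Then the expected number of selected lists is $m^{O(1)}$, whatever the value of $P$.
\end{lem}

\begin{proof}
Let $\Gamma_t$ be the maximum of $|\sfE^e_th|$ over the current entries of the lists selected before time $t$. This is a submartingale in $[0,1]$. Put $t':=t+m\Delta$ and $D_t:=\sfE((\Gamma_{t'}-\Gamma_t)_+|\cF^e_t)$. Then $\sum_{t\in\Delta\bbN}\sfE D_t^2\leq m$.

An entry $h$ of a list selected at time $t$ has $|\sfA h|\leq\Gamma_t+cD_t$. If $h^*$ attains $\Gamma_t$, say with $\sfE^e_th^*\geq0$, then the positive part of $\sfE^e_{t'}h^*-\Gamma_t$ has conditional mean at most $D_t$. The negative part has the same conditional mean, and so $\sfA h^*\geq\Gamma_t-cD_t$. A selection at time $t$ therefore requires $D_t\geq1/(2cm)$. At most $m^c$ lists are selected at any one time.
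\end{proof}

\subsection{The schemes associated to F\o lner sets}\label{subs:schemes}

Let $\Phi_k$ and $A_{k,i}$ be finite subsets of $G$, for $k_0\leq k\leq n$ and $i\in[d]$. Choose $\xi_{k,i}\in A_{k,i}$ uniformly and independently, and put $x_i:=(\xi_{k,i})_k$. Define
\[\alpha_{k,i}:=\xi_{k,d}\xi_{k,d-1}\cdots\xi_{k,i},\qquad u:=\alpha_{n,1},\qquad b_{k,i}:=\alpha_{k,i}^{-1}\alpha_{n,i}=\xi_{k,i}^{-1}b_{k,i+1}\xi_{n,i},\]
with $\alpha_{k,d+1}=b_{k,d+1}=1_G$. In \textbf{round} $k=n,n-1,\ldots,k_0$ we reveal $b_{k,d},\ldots,b_{k,1}$ in that order. In one last round we reveal $x_1,\ldots,x_d$.

Each of these steps splits an atom according to one coordinate. To obtain a protocol, append a fresh uniform variable to that coordinate, use it to cut the parts into pieces of equal probability, and reveal the piece by repeated bisection. At the end of each step the conditional laws of the $\xi_{k,i}$ are as before. Add idle steps so that every round takes the same time $\Delta$. The subscript $(k)$ will refer to the end of round $k$, and
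\[\av h_{(k)}:=\frac1{|\Phi_k|}\sum_{g\in\Phi_k}h(gu).\]
The time $\ell$ will always be the end of one of the rounds $n,\ldots,k_0$.

Call an atom of $\cF_{(k)}$ \textbf{regular} if $(\xi_{k,i})_i$ is uniform in $\prod_iA_{k,i}$ on that atom. On any atom, $\xi_{k,i}$ determines $\xi_{k',i}$ for $k'>k$. Replacing $\xi_{k,i}$ by $v\xi_{k,i}$ replaces $\xi_{k',i}$ by
\begin{equation}\label{eq:conj}
\beta v\beta^{-1}\xi_{k',i},\qquad\hbox{where}\ \beta:=\alpha_{k',i+1}^{-1}\alpha_{k,i+1}.
\end{equation}
So the atom of $x$ is regular if these elements lie in $A_{k',i}$ for all $k'>k$, all $i$ and all $v\in A_{k,i}A_{k,i}^{-1}$.

We use three instances of this construction.

\vspace{7pt}

\emph{I. Subgroups.}\quad Let $\Phi_k=A_{k,i}=F_k$ be as in Theorem A(ii). Let $\ell$ be arbitrary and $N:=2^n$.

\vspace{7pt}

\emph{II. Polynomial growth.}\quad Let $F_r$ be as in Theorem A(i), and let $|\cdot|$ be the word length. By~\cite{Gro}, $G$ has a torsion-free nilpotent subgroup $H$ of finite index. The balls $F_r$ are doubling, and there are $C,\kappa>0$ such that, for $1\leq r\leq R$,
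\begin{equation}\label{eq:annulus}
|F_{R+r}\setminus F_{R-r}|\leq C(r/R)^\kappa|F_R|
\end{equation}
and
\begin{equation}\label{eq:nil}
|\beta v\beta^{-1}|\leq CR(r/R)^\kappa\qquad\forall\beta\in H\cap F_R,\ v\in H\cap F_r.
\end{equation}
The first estimate is the annular decay of doubling length spaces~\cite{Buc,Tes}. The second follows from the comparison in~\cite{Gui} between the ball of radius $R$ and the box whose $j^{\rm th}$ layer in the Lie algebra has side $R^j$: the $j^{\rm th}$ layer of $\mathrm{Ad}(\beta)\log v$ is $O(rR^{j-1})$.

Fix $z\in G$ and a large integer $L$. Let $\cdots<r_k<r_{k,d}<\cdots<r_{k,1}<r_{k+1}<\cdots$ be a geometric progression of large integers with ratio $L$. Put
\[\Phi_k:=H\cap z^{-1}F_{r_k},\qquad A_{k,i}:=H\cap F_{r_{k,i}}.\]
Call $k$ \textbf{good} for $x$ if its atom in $\cF_{(k)}$ is regular and $|\xi_{k,i}|\leq(1-10d/L)r_{k,i}$ for all $i$. Apply~(\ref{eq:nil}) and~(\ref{eq:annulus}) to~(\ref{eq:conj}) and sum a geometric series in $k'$. This shows that each $k$ is good with probability at least $3/4$, once $L$ is large in terms of $G$ and $d$. Let $\ell$ be arbitrary, and put $N_{(k)}:=2^n$ if $k$ is good and $N_{(k)}:=0$ otherwise.

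\vspace{7pt}

\emph{III. General amenable groups.}\quad From a two-sided F\o lner sequence choose a subsequence $E_1,E_2,\ldots$ with the following property. All but a proportion $2^{-j}$ of the $\xi\in E_j$ satisfy $v\xi v'\in E_j$ for all words $v,v'$ of length at most $j$ in the elements of $E_1\cup\cdots\cup E_{j-1}$ and their inverses. Put
\[\Phi_k:=E_{k^2},\qquad A_{k,i}:=E_{k^2+d+1-i},\qquad k_0:=10d.\]
Here $\ell$ must be chosen in two steps. First choose an integer $s$ in any way, subject to $[2^s,2^{s+1})\subseteq(k_0,n]$. Then take the end of a uniformly random round in $[2^s,2^{s+1})$, and put $N:=2^s$. If $k(\ell)$ denotes this round and the $V_k$ are sets of values of $x$, then
\begin{equation}\label{eq:spread}
\sfP(x\in V_{k(\ell)},\ N\geq N_0)\leq\sum_{k\geq N_0}\frac2k\,\sfP(V_k).
\end{equation}

\begin{prop}
Each of I, II and III is an averaging scheme, with a constant that does not depend on $n$ or $\ell$. In I and III it depends only on $d$.
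\end{prop}

\begin{proof}
\emph{Step 1: (H1) for I and II.}\quad In I every atom is regular, and $\av h_{(k)}=\sfE^e_{(k)}h$ for every face $e$. So we may take $Q$ to be the conditional measure itself.

In II, fix an atom of $\cF^e_{(k)}$, and let $u_0$ be the value of $u$ at a point of it for which $k$ is good. Let $i:=\min\hat e$. On this atom, $u$ equals $\alpha_{k,i+1}\xi_{k,i}$ times a constant, and these two factors are independent. By goodness, for each value of $\alpha_{k,i+1}$ and each $g\in H\cap F_{3r_k}$, the equation $u=gu_0$ has its solution $\xi_{k,i}$ in $A_{k,i}$. Hence $u$ takes each such value $gu_0$ with conditional probability $1/|A_{k,i}|$.

Let $Q$ be obtained by conditioning on $\{b_{k-m,1}\in\Phi_ku_0\}$, reading $u$ for $b_{k-m,1}$ if $k-m<k_0$. This event is known $m$ rounds later, and $|ub_{k-m,1}^{-1}|\leq dr_k/L^m$. By doubling and~(\ref{eq:annulus}), $Q$ has bounded density, and the law of $u$ under $Q$ is within $O(L^{-\kappa m})$ of the uniform law on $\Phi_ku_0$. By the same two facts, it is enough to let $u_0$ range over a net of $m^{O(1)}$ points.

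Thus in both I and II, whenever $N>0$, some $m$-mean is within $1/m$ of $\av\cdot$ on \emph{all} functions $G\to[-1,1]$.

\vspace{7pt}

\emph{Step 2: (H2) for I and II.}\quad We may assume that $\lambda\geq n$. For each $k$ and each atom of $\cF_{(k)}$, sample $P$ values of $x_{B_r}$ from that atom. At the end of round $k$, add to $\cM^j$ the entries that $\cL^j$ would have if $x_{B_r}$ were replaced by one of these samples.

Fix $k$, an atom of $\cF^{\hat{B_r}}_{(k)}$, an entry $h_r$ and a $2m$-mean $\sfA$. By exchangeability, the true $x_{B_r}$ gives a larger value of $\max_{h_1,\ldots,h_{r-1}}|\sfA(h_1\cdots h_r)|$ than every sample with probability at most $1/P$. So $P=nm^{O(1)}$ suffices, for a suitable choice of the samples.

\vspace{7pt}

\emph{Step 3: (H1) for III.}\quad By~(\ref{eq:conj}), the atom of $\cF_{(k-1)}$ is regular with failure $O(2^{-k})$. On a regular atom, $\sfE^e_{(k-1)}h$ is an average of $h(wu)$. Here $w$ is a word of length $2d$ in the sets $A_{k-1,j}^{\pm1}$, and its law depends only on $e$ and $(\xi_{k-1,j})_j$.

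Fix $i\notin e$. For $g\in\Phi_k$, define $S^gx$ by replacing $\xi_{k',i}$ with $\alpha_{k',i+1}^{-1}g\alpha_{k',i+1}\xi_{k',i}$ for all $k'\geq k$. This map is defined off a set of probability $O(2^{-k})$. It is injective, and hence preserves measure. It fixes $x_j$ for $j\neq i$, the atom of $\cF_{(k)}$ and every $\xi_{k-1,j}$, and it sends $u$ to $gu$. The near-invariance of $\Phi_k$ now gives
\begin{equation}\label{eq:mix}
\av h_{(k)}(x)=\frac1{|\Phi_k|}\sum_{g\in\Phi_k}(\sfE^e_{(k-1)}h)(S^gx)+\hbox{error},
\end{equation}
where the supremum of the error over $|h|\leq1$ has mean $O(2^{-k})$.

Let $h$ be an $e$-variable. If it has arrived by the end of round $k$, then $h$ and $\sfE^e_{(k)}h$ are unchanged by $S^g$. Orthogonality of martingale differences therefore gives
\begin{equation}\label{eq:square}
\sum_{k>k_0}\sfE\big(|\av h_{(k)}-\sfE^e_{(k)}h|^2\,;\ h\hbox{ has arrived}\big)=O(1).
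\end{equation}
Together with~(\ref{eq:spread}), this proves (H1), with $\sfE^e_t$ as the only $m$-mean.

\vspace{7pt}

\emph{Step 4: (H2) for III.}\quad We treat each of the $m^r$ tuples of entries $h_1,\ldots,h_r$ separately. Let $e:=\hat{B_r}$, $\eps:=1/(4m)$ and $\eta_k:=1/(m^C\log^2k)$, where $C$ is a large constant. We build the $\cM^j$ as the rounds proceed. Let $\Gamma_k$ be the maximum of $|\sfE^e_{(k)}(\psi_1\cdots\psi_{r-1}h_r)|$ over the products available at the end of round $k$. Let $V_k$ be the event that all the $h_j$ have then arrived and $|\av{h_1\cdots h_r}_{(k)}|>\Gamma_k+\eps$.

Suppose that $m^c\leq k<2^{\lambda+1}$ and $\sfP(V_k)>\eta_k$. Let $g$ be uniform in $\Phi_k$ and $x':=S^gx$. By~(\ref{eq:mix}), with probability at least $\eps\eta_k/2-O(2^{-k})$ the functions $h_j$ attached to $x$ have arrived and satisfy
\begin{equation}\label{eq:gain}
|\sfE^e_{(k-1)}(h_1\cdots h_r)|(x')>\Gamma_k(x')+\eps/2.
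\end{equation}
Use primes for quantities computed from $x'$, and put $\zeta:=(\alpha'_{k-1,i})^{-1}g\,\alpha'_{k-1,i+1}$. By the two-sided near-invariance of $\Phi_k$, $\zeta$ is independent of $x'$ up to $O(2^{-k})$ in total variation. Also, $\xi_{n,i}=(b'_{k-1,i+1})^{-1}\zeta^{-1}b'_{k-1,i}$. So $x_{B_r}$ is a function of $\zeta$, $x'_{B_r}$ and the atom of $x'$ in $\cF_{(k-1)}$. Given that atom it is therefore independent of $x'_e=x_e$, up to the same error.

Hence we may freeze $x_{B_r}$ to one value on each atom of $\cF_{(k-1)}$ so that~(\ref{eq:gain}) still has probability at least $\eps\eta_k/4$. For $j<r$, add the resulting frozen $h_j$ to $\cM^j$ at the end of round $k-1$. Then $\sfE(\Gamma_{k-1}-\Gamma_k)^2\geq\eps^3\eta_k/16$.

Since $\Gamma$ is a submartingale in $[0,1]$ as $k$ decreases, the sum of $\eta_k$ over the rounds where we add entries is $O(m^3)$. So there are $m^{O(1)}\lambda^2$ such rounds. By~(\ref{eq:spread}), the probability that $x\in V_{k(\ell)}$ and $m^c\leq N\leq2^\lambda$ is
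\[O(m^{-C})+O(m^{C+3})\max_{k\geq m^c}\frac{\log^2k}{k},\]
which is small enough when $c$ is large.

Finally, apply Lemma~\ref{lem:leader} to the individual products $\psi_1\cdots\psi_{r-1}h_r$ and truncate. This gives an $e$-list of size $m^{O(1)}$ on which $\Gamma_k$ is attained to within $\eps$. By~(\ref{eq:square}) and~(\ref{eq:spread}), we may replace $\sfE^e_\ell$ by $\av\cdot$ on that list at the cost of another $\eps$.
\end{proof}

\section{Predicting variables of small entropy}\label{sec:pred}

The first two subsections apply to any protocol.

\subsection{Windows and alarms}

A set of \textbf{$e$-alarms} is a random set of times such that whether it contains $t$ is known to $e$ at time $t$. The next lemma says that several faces cannot all sound an alarm close to a given random time, unless their intersection can locate that time.

\begin{lem}\label{lem:windows}
Given a random time $\ell$ (possibly infinite), a face $D$ and numbers $K,m\geq2$, there are finite $D$-stopping times $0=\tau_0\leq\cdots\leq\tau_M$, with $M=(Km)^{O(1)}$, such that the following holds. Take any two or more distinct faces with intersection $D$, and for each a set of alarms of expected size at most $K$. Then, with failure $1/m$: if $\ell<\infty$, there is a $w$ such that either $\ell=\tau_w$, or $\tau_w<\ell<\tau_{w+1}$ and one of the faces has no alarm in $(\tau_w,\tau_{w+1}]$.
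\end{lem}

\begin{proof}
Let $t^*$ bound the finite values of $\ell$, and let $\theta>0$. Let $\tau_{w+1}$ be the first $t>\tau_w$ with $\sfP(\tau_w<\ell\leq t\,|\,\cF^D_t)>\theta$, or $t^*$ if that comes first. The events $\{\tau_w<\ell\leq\tau_{w+1}\}$ are disjoint, so $\sfP(\tau_M<t^*)\leq1/(M\theta)$.

Work on an atom of $\cF^D_{\tau_{w+1}}$. One step of the protocol at most triples a conditional probability, so here the event $\{\tau_w<\ell<\tau_{w+1}\}$ has probability at most $3\theta$. Let $S_e$ be the event that $e$ has an alarm in $(\tau_w,\tau_{w+1}]$. It depends only on $x_{e\setminus D}$. If there are $k$ faces, then each coordinate outside $D$ lies in at most $k-1$ of them. Finner's form of the Loomis--Whitney inequality~\cite{Fin} therefore gives $\sfP(\bigcap_eS_e)^{k-1}\leq\prod_e\sfP(S_e)$ on this atom. Hence
\[\sfP\Big(\{\tau_w<\ell<\tau_{w+1}\}\cap\bigcap_eS_e\Big)\leq\Big(3\theta\prod_e\sfP(S_e)\Big)^{1/k}\leq(3\theta)^{1/k}\sum_e\sfP(S_e).\]
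Averaging over atoms and summing over $w$ gives at most $(3\theta)^{1/k}kK$. Now choose $\theta$, and then $M$.
\end{proof}

\subsection{Conditional probabilities}

For non-empty $I\subseteq[d]$, let $p^I_t(Z\,|\,Y)$ be the conditional probability, given $\cF_t^{\hat I}$ and $Y$, of the value that $Z$ actually takes. We use three elementary facts. In the first, a \textbf{kernel} $q(\cdot\,|\,\cdot)$ assigns a law for $Z$ to each value of $Y$.
\begin{itemize}
\item[(P1)] If a kernel $q$ is known to $\hat I$ at time $\tau$, then, with failure $\eta$, we have $p^I_t(Z\,|\,Y)\geq\eta q(Z\,|\,Y)$ for all $t\geq\tau$.
\item[(P2)] If $Z$ has at most $2^m$ values and $\tau$ is a finite $\hat I$-stopping time, then, with failure $(1+m)\eta$, we have $p^I_\tau(Z\,|\,Y)\geq\eta p^I_t(Z\,|\,Y)$ for all $t\leq\tau$.
\item[(P3)] Let $R$ be the ratio between the conditional probabilities of the value of $Z$ given a larger and a smaller $\sigma$-algebra. Then $\sfP(R>2)\leq6\,\sfE\log R$, and $\sfE\log R$ is the drop in conditional entropy.
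\end{itemize}
For (P1), stop when the conditional probability of a value $z$ first falls below $\eta q(z\,|\,Y)$, and sum over $z$. For (P2), Doob's inequality shows that the running maximum of the conditional probability of $z$ has mean at most $\sfP(Z=z)(1-\log\sfP(Z=z))$, and these means sum to at most $1+m$. For (P3), use $\sfE(1/R)\leq1$ and the non-negativity of $\log R-1+1/R$.

We write $U\lesssim V$ if for each constant $C$ one has $U\leq m^{O_C(1)}V$ with failure $m^{-C}$. We only ever combine $m^{O(1)}$ such inequalities, so their failures can be made negligible.

\begin{lem}[Removing a face]\label{lem:remove}
Let $\cE$ be a family of faces, and for each $e'\in\cE$ let $\pi_{e'}$ be an $e'$-variable with at most $2^m$ values. Let $D$ be contained in every maximal member of $\cE$, and let $\tau_0\leq\cdots\leq\tau_M$ be finite $D$-stopping times, with $M=m^{O(1)}$. Fix a maximal $e\in\cE$, and write $\pi':=(\pi_{e'})_{e'\neq e}$ and $\pi_<:=(\pi_{e'})_{e'\subsetneq e}$. Then there are
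\begin{itemize}
\item tuples $\rho_w$, with $2^{m^{O(1)}}$ values and arrival $\tau_w$, consisting of an $((e'\cap e)\cup D)$-variable for each $e'\in\cE$ with $e'\not\subseteq e$;
\item kernels $q^I_w$, known to $e\setminus I$ at time $\tau_w$, for non-empty $I\subseteq e\setminus D$;
\item a set of $e$-alarms of expected size at most $2^{d+3}m$,
\end{itemize}
with the following property. Suppose that all the $\pi_{e'}$ have arrived by time $t$. Suppose also that either $t=\tau_w$, or $\tau_w<t<\tau_{w+1}$ and there is no alarm in $(\tau_w,\tau_{w+1}]$. Then $\pi_e$ has arrived by time $\tau_w$, and, uniformly in $t$,
\begin{equation}\label{eq:remove}
p^I_t(\pi_e\,|\,\pi',\rho_w)\lesssim q^I_w(\pi_e\,|\,\pi_<,\rho_w).
\end{equation}
\end{lem}

The faces $(e'\cap e)\cup D$ are proper subsets of $e$, since each lies in another maximal member of $\cE$.

\begin{proof}
We obtain $\rho_w$ by extending $\rho_{w-1}$, starting from the empty tuple. Work on an atom of $\cF^D_{\tau_w}$. Let $\bar\pi_{e'}$ equal $\pi_{e'}$ if this has arrived by time $\tau_w$, and the default value otherwise. On our atom it is a function of $x_{e'}$. The current tuple $\rho$ is a function of $x_e$.

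Suppose that for some $I$ the conditional entropies on this atom satisfy
\[\mathrm H(\bar\pi_e\,|\,\bar\pi_<,\rho,x_{\hat I})-\mathrm H(\bar\pi_e\,|\,\bar\pi',\rho,x_{\hat I})>\gamma.\]
By independence of the coordinates, the first term equals $\mathrm H(\bar\pi_e\,|\,\bar\pi_<,\rho,x_{e\setminus I})$, and the second is an average over the values of $x_{\hat e}$. Freeze $x_{\hat e}$ to the best such value, and append to $\rho$ the frozen $\bar\pi_{e'}$ for $e'\not\subseteq e$. This lowers the first term by more than $\gamma$. So after $O(m/\gamma)$ repetitions no such $I$ remains, and we call the result $\rho_w$. Take $\gamma:=m^{-C}$, with $C$ large enough to make the uses of (P3) below negligible.

Let $q^I_w$ be the conditional law of $\pi_e$ given $\cF^{e\setminus I}_{\tau_w}$, $\pi_<$ and $\rho_w$. Abbreviate $q^I_w(\pi_e\,|\,\pi_<,\rho_w)$ to $q^I_w$. Sound an alarm when $\pi_e$ arrives. Sound one at time $\tau_{w+1}$ if $\pi_e$ and $\pi_<$ have arrived and $q^I_{w+1}>2q^I_w$ for some $I$. The conditioning increases with $w$, so (P3) bounds the expected number of these alarms by $6m$ for each $I$.

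Now let $\tau_w<t<\tau:=\tau_{w+1}$, and let bars refer to time $\tau$. Under our hypotheses the barred and unbarred variables agree, and
\begin{align*}
p^I_t(\pi_e\,|\,\pi',\rho_w)&\lesssim p^I_\tau(\pi_e\,|\,\pi',\rho_w)\lesssim p^I_\tau(\bar\pi_e\,|\,\bar\pi',\rho_{w+1})\\
&\leq2p^I_\tau(\bar\pi_e\,|\,\bar\pi_<,\rho_{w+1})\lesssim q^I_{w+1}\leq2q^I_w.
\end{align*}
The first inequality is (P2). The second is (P1), where we use the conditional law of the unbarred variables as a kernel for the barred ones. The third has failure $6\gamma$, by (P3) and the construction. The fourth is (P1) for the face $e\setminus I$, to which the kernel on its left is known at time $\tau$. The last holds because there is no alarm.

If $t=\tau_w$, use the middle three inequalities with $\tau_w$ and $\rho_w$ in place of $\tau$ and $\rho_{w+1}$.
\end{proof}

We now apply this lemma in two different inductions. The first moves from an arbitrary random time back to a stopping time.

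\begin{prop}\label{prop:stop}
Let $(B_j)_{j\in J}$ be a non-empty family of disjoint non-empty subsets of $[d]$. Let $\pi=(\pi_j)_j$, where $\pi_j$ is a $\hat{B_j}$-variable with at most $2^m$ values, and let $\ell$ be a finite random time. Then for each $i\in J$ there is a family of $m^{O(1)}$ $\hat{B_i}$-stopping times such that the following holds with failure $1/m$. If $\pi$ has arrived by time $\ell$, then for some $i$ and some $\tau$ in its family, $\tau\leq\ell$, $\pi$ has arrived by time $\tau$, and
\[p^{B_i}_\ell(\pi)\leq m^{O(1)}p^{B_i}_\tau(\pi).\]
\end{prop}

\begin{proof}
We induct on $|J|$. If $J=\{i\}$, take the arrival of $\pi_i$. Then both probabilities are $1$.

Otherwise let $D:=\bigcap_j\hat{B_j}$. Take the times $\tau_w$ from Lemma~\ref{lem:windows}, with failure $1/(3m)$, and apply Lemma~\ref{lem:remove} to each face $\hat{B_j}$. Off the exceptional events, there are $j$ and $w$ such that $\pi_j$ has arrived by time $\tau_w\leq\ell$, and~(\ref{eq:remove}) holds at time $\ell$ for $e=\hat{B_j}$ and every $I=B_i$ with $i\neq j$.

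For each of the $m^{O(1)}$ pairs $(j,w)$, attach to $\pi_k$, for $k\neq j$, the component of $\rho_w$ on the face $\hat{B_j}\cap\hat{B_k}$. Apply the inductive hypothesis to these variables, with $m$ replaced by a suitable power. For the pair that occurs, it gives $i\neq j$ and $\tau\in[\tau_w,\ell]$ with
\[p^{B_i}_\ell(\pi',\rho_w)\leq m^{O(1)}p^{B_i}_\tau(\pi',\rho_w).\]
By~(\ref{eq:remove}) and (P1), we also have $p^{B_i}_\ell(\pi_j\,|\,\pi',\rho_w)\lesssim p^{B_i}_\tau(\pi_j\,|\,\pi',\rho_w)$. Multiply these two inequalities. Then remove $\rho_w$ by using $p^{B_i}_\tau(\rho_w\,|\,\pi)\lesssim p^{B_i}_\ell(\rho_w\,|\,\pi)$, which is again (P1).
\end{proof}

The second induction imitates the variables at a stopping time without using the coordinates in $I$. Suppose that every face in $\cE$ contains $I$. A \textbf{sampler} for $(\pi_e)_{e\in\cE}$ is a family of $(e\setminus I)$-variables $\tilde\pi_e$, with the same sets of values, which also depend on an independent random seed. Their arrivals must not depend on the seed. The \textbf{law} $q$ of the sampler is the law of $(\tilde\pi_e)_e$ as the seed varies. It is known to $\hat I$ once the sampler has arrived.

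\begin{prop}\label{prop:sampler}
Let $I\neq\emptyset$ be contained in every face of $\cE$. Let $\pi=(\pi_e)_{e\in\cE}$, where $\pi_e$ is an $e$-variable with at most $2^m$ values, and let $\tau$ be an $\hat I$-stopping time. Then there are $m^{O(1)}$ samplers such that the following holds with failure $1/m$. If $\pi$ has arrived by time $\tau<\infty$, then one of the samplers has also arrived, and its law satisfies
\[p^I_\tau(\pi)\leq m^{O(1)}q(\pi).\]
\end{prop}

\begin{proof}
We induct on the number of sets contained in members of $\cE$. The empty family is trivial.

Let $D$ be the intersection of $\hat I$ and the maximal faces of $\cE$. Apply Lemma~\ref{lem:windows} to the random time $\tau$ and these faces. Give $\hat I$ a single alarm, at time $\tau$, and give each maximal face the alarms of Lemma~\ref{lem:remove}. The face without an alarm cannot be $\hat I$. So, off the exceptional events,~(\ref{eq:remove}) holds at time $\tau$ for some maximal $e$ and some $w$ with $\tau_w\leq\tau$.

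For each pair $(e,w)$, apply the inductive hypothesis to $(\pi',\rho_w)$, merging any variables that share a face and replacing $m$ by a suitable power. Extend each of the resulting samplers by drawing $\tilde\pi_e$ from $q^I_w(\cdot\,|\,\tilde\pi_<,\tilde\rho_w)$ with a fresh seed. This uses only objects known to $e\setminus I$. By~(\ref{eq:remove}), one of these samplers has $p^I_\tau(\pi,\rho_w)\leq m^{O(1)}q(\pi,\rho_w)$. Finally discard $\tilde\rho_w$, using $q(\rho_w\,|\,\pi)\lesssim p^I_\tau(\rho_w\,|\,\pi)$.
\end{proof}

\subsection{Sampling from a long list}

From now on we work in an averaging scheme.

\begin{prop}\label{prop:core}
Let $(B_j)_{j\in J}$ be as in Proposition~\ref{prop:stop}, and let $a$ be a face disjoint from all the $B_j$. Let $\cG$ and $\cS$ be $a$-lists of size $2^m$, and let $\cL^j\subseteq\cG$ be $\hat{B_j}$-lists of size $m$. Then there are $(\hat{B_i}\cap\hat{B_j})$-lists $\cM^{ij}\subseteq\cG$ and $\hat{B_i}$-lists $\cS^i\subseteq\cS$, all of size $m^{O(1)}$, such that the following holds with failure $O(1/m)$. If $N\geq2^{c(d+1)m}$, then for all $h_j\in\cL^j_\ell$ and $\phi\in\cS_\ell$ there are $i\in J$, $\psi_j\in\cM^{ij}_\ell$ and $\phi'\in\cS^i_\ell$ with
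\[\Big|\Big\langle\phi'h_i\prod_{j\neq i}\psi_j\Big\rangle\Big|\geq\Big|\Big\langle\phi\prod_jh_j\Big\rangle\Big|-\frac4m.\]
\end{prop}

\begin{proof}
For each $\hat{B_i}$, apply (H1) to the list of all products of one entry of $\cS$ and $|J|$ entries of $\cG$. It then suffices to find an $i$ for which the conclusion holds, with loss $2/m$, for each $m$-mean of $\hat{B_i}$ in place of $\av\cdot$. We treat each tuple of entries $(h_j)_j$ separately, with failure $O(m^{-d-1})$.

Number the entries of $\cG$ as $g_1,g_2,\ldots$, and let $\pi_j$ be the number of $h_j$. Apply Proposition~\ref{prop:stop}. Then apply Proposition~\ref{prop:sampler} to $\pi':=(\pi_j)_{j\neq i}$ and $I:=B_i$, for each $i$ and each of its stopping times. We obtain $K=m^{O(1)}$ pairs, each consisting of an index $i$ and a sampler. If the $h_j$ have arrived by time $\ell$, then, off the exceptional event, for one of these pairs the sampler has arrived and $p^{B_i}_\ell(\pi')\leq Kq(\pi')$.

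Fix one pair. For a possible value $z=(z_j)_{j\neq i}$ of $\pi'$, let $\cH(z)$ be the $\hat{B_i}$-list of products $\phi h_i\prod_{j\neq i}g_{z_j}$ with $\phi\in\cS$. A product enters this list once its factors and the sampler have arrived. Run the sampler with $P$ independent seeds, with outputs $z^1,\ldots,z^P$. For each $z$, insert $\cH(z)$ at a random position among $\cH(z^1),\ldots,\cH(z^P)$ and carry out the selection of Lemma~\ref{lem:leader}. If $z$ is itself drawn from $q$, then these $P+1$ lists are exchangeable. Therefore
\[\sfE\sum_zq(z)1_{\{\cH(z)\ \mathrm{is\ ever\ selected}\}}\leq m^{O(1)}/P.\]
Let $\sigma(z)$ be the first time $t$ at which $\cH(z)$ has been selected and $\sfP(\pi'=z\,|\,\cF_t^{\hat{B_i}})\leq Kq(z)$. By optional stopping,
\[\sfP(\sigma(\pi')<\infty)\leq K\,\sfE\sum_zq(z)1_{\{\sigma(z)<\infty\}}\leq Km^{O(1)}/P.\]
Choose $P=m^{O(1)}$, and fix seeds and positions for which this is small enough for all $K$ pairs.

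For the pair that occurs, $\cH(\pi')$ has then not been selected by time $\ell$. So for each $m$-mean, one of the $\cH(z^s)$ scores within $1/m$ of it or better. Put the functions $g_{z^s_j}$ into $\cM^{ij}$, as soon as both the sample and the entry have arrived. This is legitimate because $z^s_j$ is a $(\hat{B_i}\cap\hat{B_j})$-variable.

Finally, for each product $h_i\prod_jg_{z^s_j}$, apply Lemma~\ref{lem:leader} to its multiples by the individual entries of $\cS$. Put the selected entries into $\cS^i$ and truncate. This costs another $1/m$.
\end{proof}

\section{Short lists of witnesses}

Call a quantity \textbf{tame} if it is bounded by a tower of exponentials, of height $O(1)$, in the relevant parameters. A small parameter such as $\eps$ enters through its reciprocal.

\begin{thm}\label{thm:main}
There is a tame function $C(\eps)$ with the following property. In any averaging scheme, for any $m\geq1/\eps\geq2$, any partition and any lists $\cL^j$ of size $m$, there are lists of size $m^{C(\eps)}$ which, with failure $1/m$, are $\eps$-witnesses when $N\geq m^{2c}$.
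\end{thm}

We induct on the number $r$ of blocks. The case $r=1$ is trivial, so let $r\geq2$ and assume the theorem for fewer blocks. For a fixed scheme, let $W(\eps,\lambda,C)$ be the assertion of the theorem for all $m\geq1/\eps$ and all partitions into $r$ blocks, but with the size bound $\max(m,\lambda)^C$.

\begin{prop}\label{prop:log}
There is a tame function $C_0(\eps)\geq2c$ such that
\[W\big(\eps/(100r),\lambda,C\big)\quad\Longrightarrow\quad W\big(\eps,\max(\log_2\lambda,C),C_0(\eps)\big).\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main} from Proposition~\ref{prop:log}]
Since $N$ is bounded, (H2) gives a finite $\lambda_*$, depending on the scheme, such that $W(\eps',\lambda_*,2c)$ holds for every $\eps'$. Put $\eps_j:=\eps/(100r)^j$ and $\lg y:=\max(2,\log_2y)$. Applying the proposition $k$ times gives $W(\eps,\lambda,C_0(\eps))$ with
\[\lambda=\max\Big(\lg^{(k)}\lambda_*,\ \max_{1\leq j\leq k}\lg^{(j-1)}C_0(\eps_j)\Big),\]
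where the superscripts denote iteration. For large $k$ the first term is $2$. Since $C_0$ is bounded by a tower of fixed height, while $1/\eps_j$ grows only exponentially in $j$, the second term has a tame bound which does not depend on $k$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:log}]
Let $\eps_1:=\eps/(100r)$. In this proof all faces are unions of blocks, and we identify the blocks with $1,\ldots,r$.

A \textbf{type} is a pair of faces $p=(a,e)$ with $a\subseteq e$. Types are ordered by inclusion in both components. A type is \textbf{low} if $|a|\leq r-2$. The only other types are the $(\hat\jmath,\hat\jmath)$, where $\hat\jmath:=[r]\setminus\{j\}$. A \textbf{system} of complexity $M$ consists of an $a$-list $\cG^a$ of size $2^M$ for each face $a$, and an $e$-list $\cL^{(a,e)}\subseteq\cG^a$ of size $M$ for each type. Thus $\cL^{(a,e)}$ holds a few functions known to $a$ and chosen by $e$.

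\vspace{7pt}

\emph{Step 1: Three rules.}\quad We will choose tame integers $1/\delta$ and $S$ below. We build an increasing sequence of systems of complexities $m_0,\ldots,m_S$. The first has $\cG^{\hat\jmath}=\cL^{(\hat\jmath,\hat\jmath)}=\cL^j\cup\{1\}$, and its other lists are $\{1\}$.

Say that a function \textbf{has type $p$} if it belongs to $\cL^p_\ell$, and \textbf{lies over $a$} if it belongs to $\cG^a_\ell$. A \textbf{product below $a$} is a product of one function lying over each proper subset of $a$. We arrange that the following rules hold, with inputs from one system and outputs in the next.
\begin{itemize}
\item[(R1)] If $h_1,\ldots,h_q$ have types $\leq p$ and $q\leq1/\delta$, then their product has type $p$. So does every function of $\lfloor h_1/\delta\rfloor,\ldots,\lfloor h_q/\delta\rfloor$ with values in $\delta\bbZ\cap[-1,1]$. Likewise, if the $h_i$ lie over subsets of $a$, then these functions lie over $a$.
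\item[(R2)] Let $h$ lie over $a$, and let $b$ be a product of one function lying over each face $a'\not\supseteq a$. Then $|\av{h\phi}|\geq|\av{hb}|-\delta$ for some product $\phi$ below $a$. If $|a|=r-1$, the loss is $\eps_1$ instead of $\delta$.
\item[(R3)] Let $(e_j)_{j\in J}$ be one or more faces which contain $a$ and have disjoint complements. Let $h_j$ have type $(a,e_j)$, and let $\phi$ be a product below $a$. Then $|\av{h_i\psi}|\geq|\av{\phi\prod_jh_j}|-\delta$ for some $i\in J$ and some product $\psi$ of functions of types $(a,e_i\cap e_j)$, $j\neq i$, and $(a',e_i)$, $a'\subsetneq a$.
\end{itemize}
For (R1), simply add these functions to the lists. For (R2), merge the blocks outside $a$ into a single last block, and group the factors of $b$ according to a block of $a$ that they omit. If $|a|\leq r-2$, apply the inductive case of Theorem~\ref{thm:main} to the resulting lists of size $2^{O(m_k)}$. If $|a|=r-1$, apply $W(\eps_1,\lambda,C)$. For (R3), apply Proposition~\ref{prop:core} with $\cG:=\cG^a$ and with $\cS$ the list of products below $a$, and then split the entries of each $\cS^i$ into their factors.

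For a suitable tame $C_1(\eps)$ we may take
\[m_0:=\max(m,\log_2\lambda,C)^{C_1},\qquad m_{k+1}:=m_k^{C_1}.\]
The point here is that (R2) only produces lists of size $2^{O(m_k^2)}$, because $m_k$ exceeds $\log_2\lambda$, $C$ and the exponents given by the inductive hypothesis. With failure $1/(2m)$, all the rules hold when $N\geq2^{m_{S+1}}$. The range $m^{2c}\leq N\leq2^{m_{S+1}}$ is covered by (H2), with failure $1/m^2$ and lists of size $m_{S+1}^c$. So it remains to show that, when the rules hold, the final lists of types $(\hat\jmath\cap\hat r,\hat\jmath\cap\hat r)$ are $\eps$-witnesses.

The rest of the proof takes place at a single outcome, in the probability space $(G,\av\cdot)$. It consists of energy-increment loops, nested and composed to depth $O(1)$. In each loop the required accuracy is fixed before the loop begins. Consequently it uses the rules a tame number of times, and every correlation that it relies on has a tame reciprocal. These bounds do not depend on $\delta$. They fix our choice of $S$ and $\delta$, and allow us to neglect errors $O(\delta)$, such as those from rounding a function in order to apply (R1).

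An event has type $p$ if its indicator does. We repeatedly use the following observation. Suppose that $\cB$ is a finite algebra and $|\av{(h-\sfE(h|\cB))\psi}|\geq\eta$, where $\psi$ is a product of $O(1)$ functions bounded by $1$. Write each factor $\psi_i$ as the average of $\mathrm{sign}(\psi_i-s)$ over $s\in[-1,1]$. This shows that adjoining to $\cB$ one level set of each factor can raise $\av{\sfE(h|\cB)^2}$ by $\eta^2/2$. We call this \textbf{refining $\cB$ by $\psi$}. The new events have the same types as the factors.

\vspace{7pt}

\emph{Step 2: Replacement.}\quad For a low type $p$, consider the following statement.
\begin{itemize}
\item[$(\mathrm I_p)$] Let $h$ have type $p$, let $b$ be a product of functions of low types $\not\geq p$, and let $|\av{hb}|\geq\eta$. Then $|\av{h\psi}|\geq\eta'$ for some product $\psi$ of functions of types $<p$, where $1/\eta'$ is tame in $\eta$.
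\end{itemize}
We claim that it has this consequence. Let $v$ be the tuple of indicators of some events of type $p$, and $y$ that of some events of low types $\not\geq p$, with $k$ events in all. Let $|\Theta|\leq1$. Then there is a function $v'$ of tamely many (in $k$ and $\eta$) events of types $<p$ such that
\begin{equation}\label{eq:replace}
\av{\Theta(v',y)}\geq\av{\Theta(v,y)}-\eta.
\end{equation}

To see this, start with the trivial algebra $\cB$, and put $q_z:=\sfE(1_{\{v=z\}}|\cB)$. While there are values $z,z'$ with
\[|\av{(1_{\{v=z\}}-q_z)1_{\{y=z'\}}}|>2^{-k}\eta,\]
apply $(\mathrm I_p)$ and refine $\cB$. Since $\sum_z\av{q_z^2}\leq1$, this stops after a tame number of steps. Now use one uniform random number to draw a $\cB$-measurable $v'$ from the probabilities $(q_z)_z$. Then~(\ref{eq:replace}) holds on average, and hence for some value of that number.

\vspace{7pt}

\emph{Step 3: Proof of $(\mathrm I_p)$ for all low types.}\quad Let $p=(a,e)$. We use downward induction on $|a|$. In this step `large' means bounded below in absolute value by the reciprocal of a tame quantity.

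Replace the factors of $b$ by sign functions, and approximate $h$ to within $\eta/10$ by a function of $O(1/\eta)$ level sets. By Step 2 we can remove the events of types $(a',e')$ with $|a'|>|a|$, one maximal type at a time, at a total cost of $\eta/10$. This leaves $h$ untouched, and the new types are still $\not\geq p$. Expanding the new $b$ into atoms, we may therefore assume that $b$ is a product whose factors have types $(a',e')\not\geq p$ with $|a'|\leq|a|$, and that $\av{hb}$ is large.

The factors with $a'\neq a$ lie over faces which do not contain $a$. For each of the others, $e'$ omits some $j\in e\setminus a$. So (R2) gives a large value of
\begin{equation}\label{eq:J}
\Big\langle\phi\,h\prod_{j\in J}b_j\Big\rangle,
\end{equation}
where $J\subseteq e\setminus a$, $b_j$ has type $(a,\hat\jmath)$, and $\phi$ is a product below $a$. We show by induction on $|J|$ that this implies the conclusion of $(\mathrm I_p)$. For $J=\emptyset$ it is (R3).

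Otherwise start with trivial algebras $\cB_j$, and put $b'_j:=b_j-\sfE(b_j|\cB_j)$. Suppose that $\av{\phi h\prod_jb'_j}$ is at least half of~(\ref{eq:J}) in absolute value. Apply (R3) to $h$ and the $b'_j/2$, with the faces $e$ and $\hat\jmath$ for $j\in J$. If it returns the face $e$, we are done. If it returns $\hat\jmath$, refine $\cB_j$. The new events have types
\[(a,\hat\jmath\cap\hat k)\ \ (k\in J\setminus\{j\}),\qquad(a,e\setminus\{j\}),\qquad(a',\hat\jmath)\ \ (a'\subsetneq a),\]
so $b'_j/2$ still has type $(a,\hat\jmath)$. After tamely many refinements, either we are done or the supposition fails.

In the latter case, telescoping $\prod_jb_j-\prod_jb'_j$ gives a large term in which some $b_j$ is replaced by $\sfE(b_j|\cB_j)$. We may replace this in turn by the indicator of an atom of $\cB_j$. Absorb the three kinds of factors of that indicator into the $k^{\rm th}$ function, into $h$ and into $\phi$, respectively. This gives a large expression~(\ref{eq:J}) with $J\setminus\{j\}$ in place of $J$. The factor absorbed into $h$ has type $<p$, so the inductive hypothesis completes the step.

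\vspace{7pt}

\emph{Step 4: Conclusion.}\quad Let $h_j\in\cL^j_\ell$, and assume without loss of generality that $\alpha:=\av{h_1\cdots h_r}\geq0$. Start with trivial algebras $\cB_j$, and write $\tilde h_j:=\sfE(h_j|\cB_j)$. For $j=r,r-1,\ldots,1$ in turn, refine $\cB_j$ until
\[|\av{h_1\cdots h_{j-1}(h_j-\tilde h_j)\tilde h_{j+1}\cdots\tilde h_r}|\leq8\eps_1.\]
While this fails, (R2) followed by (R3) with the single face $\hat\jmath$ shows that $h_j-\tilde h_j$ has correlation at least $\eps_1$ with a product of functions of low types $(a',\hat\jmath)$. So $O(\eps^{-2})$ refinements suffice. We obtain $\av{\tilde h_1\cdots\tilde h_r}\geq\alpha-8r\eps_1$, and all the events involved have low types.

Now use Steps 2 and 3 to remove all events of types $(a,e)$ with $r\in e$, one maximal type at a time, at a total cost of $\eps_1$. This does not affect $\tilde h_r$. Each replacement only lowers types. So for $j<r$, the function $\tilde h_j$ becomes a function $\psi_j$, bounded by $1$, of events whose types have $e\subseteq\hat\jmath\cap\hat r$. By (R1), $\psi_j$ has the low type $(\hat\jmath\cap\hat r,\hat\jmath\cap\hat r)$, and
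\[\av{\psi_1\cdots\psi_{r-1}\tilde h_r}\geq\alpha-9r\eps_1.\]

If $|\av{\psi_1\cdots\psi_{r-1}(h_r-\tilde h_r)}|\leq\eps_1$, then the $\psi_j$ are the required witnesses. Otherwise refine $\cB_r$ by $\psi_1\cdots\psi_{r-1}$, reset the other algebras, and begin this step again. The algebra $\cB_r$ can be refined only $O(\eps^{-2})$ times in all, so this process ends.
\end{proof}

\section{Proof of convergence}

\subsection{Fluctuations in an averaging scheme}

\begin{prop}\label{prop:epochs}
For each $\eta>0$ there is a $J=J(d,c,\eta)$ with the following property. In an averaging scheme, let $h=\prod_{e\in\cE}h_e$, where each $h_e$ is an $e$-variable whose values are functions $G\to[-1,1]$. Then for each $x$ one can choose a partition of time into at most $J$ intervals, and a set of \textbf{valid} times, such that:
\begin{enumerate}
\item[(1)] with failure $\eta$, if $N\geq J$ and all the $h_e$ have arrived by time $\ell$, then $\ell$ is valid;
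\item[(2)] $|\av h_t-\av h_{t'}|\leq\eta$ whenever $t$ and $t'$ are valid and lie in the same interval.
\end{enumerate}
\end{prop}

\begin{proof}
It suffices to prove this with $O(\eta)$ in place of $\eta$.

\vspace{7pt}

\emph{Step 1.}\quad First suppose that $h$ is a single $e$-variable. Let $m:=\lceil2/\eta\rceil$. Call $t$ valid if $h$ has arrived and $\av h_t$ is within $1/m$ of one of its $m$-means. Then (H1) gives (1).

An $m$-mean of $h$ differs from $\sfE^e_th$ by at most $c\,\sfE(|\sfE^e_{t+m\Delta}h-\sfE^e_th|\,|\,\cF^e_t)$. The expected number of $t\in\Delta\bbN$ at which this exceeds $1/m$ is $O(m^3)$. Make each such $t$ an interval by itself. Also begin a new interval whenever the martingale $\sfE^e_th$ has moved by a further $1/m$, which happens $O(m^2)$ times on average. If there are more than $J$ intervals, declare no time valid. This has probability at most $\eta$ for large $J$.

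\vspace{7pt}

\emph{Step 2.}\quad In general, induct on the number of sets contained in members of $\cE$, the empty product being trivial. Let $e\in\cE$ be maximal, and write $h=h_eb$. Partition $[d]$ into the singletons of $e$ and the last block $\hat e$. Each factor of $b$ omits one of these singletons.

Let $\cH^0:=\{h_e\}$. Given the $e$-list $\cH^s$, apply Theorem~\ref{thm:main} to a rescaled copy of it and to the factors of $b$. We obtain boundedly many products $\psi$ of variables on proper subsets of $e$ such that, with failure $\eta^3$ and for large enough $N$, the following holds at $t=\ell$:
\begin{equation}\label{eq:wit}
\hbox{for each }g\in\cH^s_t\hbox{ some available }\psi\hbox{ has }|\av{g\psi}_t|\geq|\av{gb}_t|-\eta.
\end{equation}
Let $\cH^{s+1}$ consist of all the functions $g\pm\eta\psi$. Do this for all $s\leq\eta^{-2}$.

Apply Step 1 to each of the $e$-variables $g\psi$, rescaled, and the inductive hypothesis to each product $\psi b$. Use a parameter so small that the total failure is at most $\eta$ and each error in (2) is at most $\eta^2$. Take the common refinement of all the partitions, and cut it also at every arrival. Call $t$ valid if the factors of $h$ have arrived,~(\ref{eq:wit}) holds for all $s$, and $t$ is valid for each of these auxiliary products whose factors have arrived.

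Let $t$ and $t'$ be valid times in one interval. Suppose that $g\in\cH^s$ has $|\av{gb}|>3\eta$ at $t$ or at $t'$. By~(\ref{eq:wit}) and the choice of intervals, some $\psi$ has $|\av{g\psi}_t|\geq\eta$. So one of $g\pm\eta\psi$ has mean square at time $t$ at most $\av{g^2}_t-\eta^2$. Starting from $h_e$, after at most $\eta^{-2}$ such moves we reach
\[h_e=g+\eta\sum_s\pm\psi_s,\qquad|\av{gb}_t|,\ |\av{gb}_{t'}|\leq3\eta.\]
Each $\av{\psi_sb}$ changes by at most $\eta^2$ between $t$ and $t'$. Hence $|\av h_t-\av h_{t'}|\leq7\eta$.
\end{proof}

\subsection{Transference to measure-preserving actions}

By multilinearity we may assume that each $f_j$ takes values in $[-1,1]$. In any of the schemes of Subsection~\ref{subs:schemes}, and for $\omega\in\Omega$, put $\omega_x:=\prod_iT_i^{\alpha_{n,i}}\omega$ and
\[h_j(v):=f_j\Big(\prod_{i\leq j}T_i^{v(\xi_{n,i-1}\cdots\xi_{n,1})^{-1}}\prod_{i>j}T_i^{\alpha_{n,i}}\,\omega\Big),\qquad v\in G.\]
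This does not involve $x_j$, so $h_j$ is a $([d]\setminus\{j\})$-variable with arrival $0$. For $v=gu$ the exponent of $T_i$ in the first product is $g\alpha_{n,i}$. Since the actions commute, it follows that
\begin{equation}\label{eq:transfer}
\av{h_1\cdots h_d}_{(k)}=\Lambda_{\Phi_k}(\omega_x).
\end{equation}
If $\omega$ has law $\mu$, then $\omega_x$ has law $\mu$ and is independent of $x$.

\begin{proof}[Proof of Theorem A]
Use scheme I or II, regarding every $k$ as good in scheme I. Let $\eta:=\eps/10$, let $J$ be given by Proposition~\ref{prop:epochs}, and let $K\geq4J/\eps$.

Suppose that $(\Lambda_{\Phi_k})_k$ has $K$ fluctuations of size $\eps$ on a set of measure greater than $\eps$. For some $n$ with $2^n\geq J$, the same is true using only $k\leq n$. Choose $K$ such fluctuations measurably at each point of that set. Any two given rounds are both good with probability at least $1/2$. So there is an $\omega$ for which the expected number of chosen fluctuations of $\omega_x$ with two good endpoints is at least $\eps K/2$.

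Let $\ell$ be uniformly distributed among the $2K$ endpoints, when these are defined. At most $J$ of the fluctuations have their endpoints in different intervals. By~(\ref{eq:transfer}), each of the others has an endpoint which is not valid. Therefore
\[\eta\geq\frac{\eps K/2-J}{2K}\geq\frac\eps8,\]
which is false. This proves the bound on fluctuations, and so $\Lambda_{\Phi_k}$ converges almost everywhere. In case (ii) the limit is $\Lambda$ by norm convergence, and $K$ depends only on $d$ and $\eps$.

In case (i), split $F_r$ among the cosets $zH$. By~(\ref{eq:annulus}) the balls form a F\o lner sequence, so the proportion in each coset converges. The average over $F_r\cap zH$ is the average over $H\cap z^{-1}F_r$ for the functions $f_i\circ T_1^z\cdots T_i^z$. Hence, for each integer $q\geq1$, the averages $\Lambda_{F_r}$ converge almost everywhere along $r=qL^{(d+1)k}$, and by norm convergence the limit is $\Lambda$. Given $Q$, every large radius is within a factor $1+1/Q$ of one of these radii with $q\leq QL^{d+1}$. So~(\ref{eq:annulus}) gives
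\[\limsup_{n\to\infty}|\Lambda_{F_n}-\Lambda|=O(Q^{-\kappa})\quad\hbox{almost everywhere.}\]
Now let $Q\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Use scheme III. Its sets $\Phi_k$ do not depend on $d$ or on the actions. It suffices to show that
\[D_s:=2^{-s}\sum_{2^s\leq k<2^{s+1}}|\Lambda_{\Phi_k}-\Lambda|\longrightarrow0\quad\hbox{almost everywhere.}\]
Suppose instead that $\int\limsup_sD_s\,d\mu>\eps>0$. Let $\eta:=\eps/10$, let $J$ be given by Proposition~\ref{prop:epochs}, and let $K\geq J/\eta$. By norm convergence we may choose $s_1<\cdots<s_{K+1}$, with $2^{s_1}>\max(J,k_0)$, such that
\[\int D_{s_w}\,d\mu\leq\eta\quad\hbox{and}\quad\int\max_{s_w\leq s<s_{w+1}}D_s\,d\mu\geq\eps\qquad\forall w\leq K.\]
Let $n:=2^{s_{K+1}}$, and fix $\omega$.

Choose $w\leq K$ uniformly, and let $s\in[s_w,s_{w+1})$ maximize $D_s(\omega_x)$. Choose $k$ uniformly in $[2^{s_w},2^{s_w+1})$ and $k'$ uniformly in $[2^s,2^{s+1})$. Let a fair coin decide whether $\ell$ is the end of round $k$ or of round $k'$. This random time has the form required by scheme III.

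With failure $2\eta+J/K\leq3\eta$, the ends of both rounds are valid and lie in the same interval. By~(\ref{eq:transfer}),
\[\sfE|\Lambda_{\Phi_{k'}}(\omega_x)-\Lambda_{\Phi_k}(\omega_x)|\leq7\eta.\]
Integrating over $\omega$ and using the triangle inequality gives $\eps\leq\eta+7\eta$, a contradiction.
\end{proof}

\end{document}
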